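\documentclass[12pt]{amsproc}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{hypothesis}[theorem]{\sc Hypothesis}

\title[Commutators of bounded order]{On groups in which commutators have bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Let $w$ be a multilinear commutator word and $n$ any positive integer. We solve the restricted Burnside problem for the law $w^n=1$: if a residually finite group $G$ satisfies this law, then $w(G)$ is locally finite. This answers Problem 17.126 of the Kourovka Notebook, and Problem 15.104 for all multilinear commutators. The groups that satisfy $w^n=1$ and have $w(G)$ locally finite form a variety. We also show that, in a finite group satisfying the law, the order of a product of $m$ values of $w$ is at most quasi-polynomial in $m$, and at most polynomial when $w=[x,y]$.
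\end{abstract}
\maketitle

\section{Introduction}

A profinite group all of whose elements have finite order is locally finite. This theorem of Wilson and Zelmanov \cite{Wil,Zel} grew out of the solution of the restricted Burnside problem \cite{ze1,ze2}. Recently Peng and Yang showed that such a group even has finite exponent \cite{PY}. One would like to have similar results in which the hypothesis concerns only commutators and the conclusion concerns the commutator subgroup.

Much is known when the commutators of a profinite group $G$ lie in a countable union of subgroups. If the subgroups are periodic, then $G'$ is locally finite \cite{AS0,DMS}. If they are nilpotent, then $G'$ is finite-by-nilpotent, as was proved by Shumyatsky \cite{Sh16}. In these theorems the covering subgroups supply information on \emph{products} of commutators. Behind them stands the question of what can be said when only the orders of individual commutators are known (see \cite[Section 4]{AS}). This article deals with that question when the orders are bounded.

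A multilinear commutator word is one obtained by nesting commutators, with no variable used twice. The subgroup generated by the values of a word $w$ in a group $G$ is denoted by $w(G)$. Shumyatsky asked whether $G'$ must be locally finite when $G$ is residually finite and satisfies the law $[x,y]^n=1$ \cite[Problem 17.126]{kour}. He asked the same about $w(G)$ and the law $w^n=1$ \cite[Problem 15.104]{kour}. For $w=x$ this is the restricted Burnside problem. Some finiteness assumption is needed, since a group satisfying $[x,y]^n=1$ can have a non-periodic commutator subgroup \cite{DK}.

For multilinear commutators, Shumyatsky obtained a positive answer when $n$ is a prime power \cite{Sh99,Sh00}. For arbitrary $n$ he did so under the stronger hypothesis that all products of $68$ commutators \cite{Sh11}, or of $896$ values of $w$ \cite{Sh12}, have order dividing $n$. We remove both restrictions.

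\begin{theorem}\label{a} Let $w$ be a multilinear commutator word and $n$ a positive integer. If a residually finite group $G$ satisfies the law $w^n=1$, then $w(G)$ is locally finite.
\end{theorem}

\begin{theorem}\label{b} Let $w$ be a multilinear commutator word and $n$ a positive integer. The groups $G$ that satisfy the law $w^n=1$ and have $w(G)$ locally finite form a variety.
\end{theorem}

A group is locally graded if each of its nontrivial finitely generated subgroups has a proper subgroup of finite index. Both theorems above follow from our main result.

\begin{theorem}\label{mainth} Let $w$ be a multilinear commutator word and $n$ a positive integer. There is a function $f$, depending only on $w$ and $n$, such that the following conditions on a group $G$ satisfying the law $w^n=1$ are equivalent.
\begin{enumerate}
\item The subgroup $w(G)$ is locally graded;
\item The subgroup $w(G)$ is locally finite;
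\item For each $m$, any $m$ values of $w$ generate a subgroup of order at most $f(m)$.
\end{enumerate}
\end{theorem}

Khukhro and Shumyatsky \cite{KS} discuss the stronger conjecture that, for a finite group satisfying $w^n=1$, the exponent of $w(G)$ is bounded in terms of $w$ and $n$. In this direction we prove that the order of a product of values can grow only slowly with the number of factors.

\begin{theorem}\label{growth} Let $w$ be a multilinear commutator word and $n$ a positive integer. There are integers $k=k(w)$ and $e=e(w,n)$ such that, in every finite group satisfying $w^n=1$, each product of at most $2^r$ values of $w$ has order dividing $e^{\binom{r+k}{k}}$.

For $w=[x,y]$ one can take $k=1$. Consequently, if $G$ is a $d$-generator finite or profinite group satisfying $[x,y]^n=1$, then $G'$ has exponent at most $(2d)^C$, where $C$ depends only on $n$.
\end{theorem}

The estimate in Theorem \ref{growth} is also the key to Theorem \ref{mainth}. The obstacle for composite $n$ has been the lack of a bound for the Fitting height. The method of Hall and Higman \cite{HH} bounds the $p$-length in terms of the exponent of a Sylow $p$-subgroup, and here that exponent is unknown. However, the method needs only about $2a$ commutators to reach the order $p^a$. Thus, in a group of large $p$-length the order of a product of $m$ commutators can grow exponentially with $m$. On the other hand, by repeatedly cutting a product in half we show that inside a $p$-group the growth is subexponential. Comparing the two rates gives the bound.

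The proofs use Zelmanov's theorems and the classification of finite simple groups. They do not settle the conjecture on the exponent of $w(G)$, even for $p$-groups, nor its profinite version, in which the orders of the values are finite but not assumed bounded.

\section{On products of commutators}

We write $[x,y]=x^{-1}y^{-1}xy$. A quantity is $(a,b,\dots)$-bounded if it is bounded above by a function of $a,b,\dots$ alone. A subset of a group is normal if it is closed under conjugation, and symmetric if it is closed under taking inverses. We will use the identities
\begin{equation}\label{id}
[ab,c]=[a^b,c^b][b,c],\qquad [a,b]^{-1}=[b,a]=[a,b^{-1}]^b.
\end{equation}

The derived words $\delta_j$ have the following sets of values in a group $G$:
\[X_0(G)=G,\qquad X_{j+1}(G)=\{[a,b]\mid a,b\in X_j(G)\}.\]
The set $X_j(G)$ is normal and symmetric, contains $1$, and generates the $j$th derived subgroup $G^{(j)}$. By induction $X_{j+1}(G)\subseteq X_j(G)$, so $X_j(G)$ is closed under taking commutators.

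For every multilinear commutator word $w$ there is $k\geq1$ such that all $\delta_k$-values are $w$-values. Indeed, any $k$ works for $w=x$, and if $k$ works for both $u$ and $v$, then $k+1$ works for $[u,v]$. For $w=[x,y]$ we can take $k=1$.

The next lemma is a special case of a theorem of Nikolov and Segal \cite[Theorem 1.2]{NS2}.

\begin{lemma}\label{ns} There is a function $s(m)\geq2$ with the following property. If $H=\langle x_1,\dots,x_m\rangle$ is a finite group, then every element of $H'$ is a product of $s(m)$ commutators of the form $[h,x_i^{\pm1}]$ with $h\in H$.
\end{lemma}

\begin{lemma}\label{width} There is a function $b(j,m)\geq1$ with the following property. If $G$ is a finite group and $x_1,\dots,x_m\in X_j(G)$, then every element of $\langle x_1,\dots,x_m\rangle$ is a product of $b(j,m)$ elements of $X_j(G)$.
\end{lemma}
\begin{proof} We can take $b(0,m)=1$. Let $j\geq1$ and write $x_i=[u_i,v_i]$ with $u_i,v_i\in X_{j-1}(G)$. Let $F$ be the subgroup generated by all $u_i$ and $v_i$, so that $\langle x_1,\dots,x_m\rangle\leq F'$. By Lemma \ref{ns} an element of $F'$ is a product of $s(2m)$ commutators $[h,u]$ with $h\in F$ and $u\in X_{j-1}(G)$. By induction on $j$, each such $h$ is a product of $b(j-1,2m)$ elements of $X_{j-1}(G)$. Then \eqref{id} expresses $[h,u]$ as a product of the same number of elements of $X_j(G)$. So we can take $b(j,m)=s(2m)b(j-1,2m)$.
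\end{proof}

We now come to the halving argument. It is easiest to see for $k=1$. If $g_1^N=g_2^N=1$, then $(g_1g_2)^N$ lies in $\langle g_1,g_2\rangle'$. It is therefore a product of $s(2)$ commutators, however complicated $g_1$ and $g_2$ may be. Hence doubling the length of a product costs only a bounded factor in its order. For larger $k$ we apply this remark at each level of the derived series.

\begin{proposition}\label{halving} For every $k\geq1$ there is a number $\mu=\mu(k)$ with the following property. Let $G$ be a finite group and $Y$ a normal symmetric subset containing $X_k(G)$. Suppose that every product of $\mu$ elements of $Y$ has order dividing $e$. Then, for each $r\geq0$, every product of $2^r$ elements of $Y$ has order dividing $e^{\binom{r+k}{k}}$.
\end{proposition}
\begin{proof} Put $m_0=2$ and $m_{j+1}=s(m_j)b(j,m_j)$, and let $\mu=\max\{2^k,m_k\}$. Since $1\in Y$, the hypothesis also applies to products of fewer than $\mu$ elements. Write $X_j=X_j(G)$. Let $Z_{0,r}$ be the set of products of $2^r$ elements of $Y$, and define
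\[Z_{j+1,r}=\{[z,x]\mid z\in Z_{j,r},\ x\in X_j\}.\]
By induction on $j$ and \eqref{id}, the set $Z_{j,r}$ is normal and symmetric, contains $1$, and is contained in $X_j$. We need three further properties.
\begin{enumerate}
\item[(a)] Each element of $Z_{j,0}$ is a product of $2^j$ elements of $Y$.
\item[(b)] Each element of $Z_{j,r+1}$ is a product of two elements of $Z_{j,r}$.
\item[(c)] If $H$ is generated by $m_j$ elements of $Z_{j,r}$, then each element of $H'$ is a product of $m_{j+1}$ elements of $Z_{j+1,r}$.
\end{enumerate}
Both (a) and (b) are clear for $j=0$. They follow in general by induction, using $[z,x]=z^{-1}z^x$ for (a) and the first identity in \eqref{id} for (b). To prove (c), use Lemma \ref{ns} to write an element of $H'$ as a product of $s(m_j)$ commutators $[h,z]$ with $h\in H$ and $z\in Z_{j,r}$. By Lemma \ref{width}, $h$ is a product of $b(j,m_j)$ elements of $X_j$. Hence $[h,z]$ is a product of $b(j,m_j)$ commutators $[x',z']$ with $x'\in X_j$ and $z'\in Z_{j,r}$. Each of these is the inverse of an element of $Z_{j+1,r}$, and (c) follows.

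For $0\leq j\leq k$ set $\alpha(j,r)=\binom{r+k-j}{k-j}$. Then $\alpha(j,0)=\alpha(k,r)=1$, and for $j<k$ we have
\begin{equation}\label{pascal}
\alpha(j,r+1)=\alpha(j,r)+\alpha(j+1,r+1).
\end{equation}
We show by induction on $r$ that, for all $j\leq k$, the elements of $Z_{j,r}$ have order dividing $e^{\alpha(j,r)}$. The case $j=0$ is the proposition. For $r=0$ the assertion follows from (a). Assume that it holds for $r$. In view of (b) and the inequality $m_j\geq2$, it suffices to prove that every product $g$ of $m_j$ elements of $Z_{j,r}$ has order dividing $e^{\alpha(j,r+1)}$.

For this we use downward induction on $j$. If $j=k$, then $g$ is a product of $m_k$ elements of $X_k\subseteq Y$, and so $g^e=1$. Let $j<k$, and let $H$ be the subgroup generated by the $m_j$ factors of $g$. These factors have order dividing $N=e^{\alpha(j,r)}$, whence $g^N\in H'$. By (c), $g^N$ is a product of $m_{j+1}$ elements of $Z_{j+1,r}$. So its order divides $e^{\alpha(j+1,r+1)}$. Now \eqref{pascal} gives the required bound for the order of $g$.
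\end{proof}

\section{On soluble groups in which commutators have bounded order}

In this section we bound the Fitting height of a finite soluble group that satisfies the following hypothesis.

\begin{hypothesis}\label{hyp} The numbers $k$ and $n$ are positive integers, and $G$ is a group in which every $\delta_k$-value has order dividing $n$.
\end{hypothesis}

The hypothesis is inherited by subgroups and quotients. Zelmanov's work enters through the next lemma, due to Shumyatsky \cite[Lemma 3.2]{Sh02}. It is restated in this form in \cite[Section 4]{DKS}.

\begin{lemma}\label{nilp} Assume Hypothesis \ref{hyp}. Let $H$ be a nilpotent $t$-generator subgroup of $G$ that is generated by some subset of $X_k(G)$. Then $H$ has finite $(k,n,t)$-bounded order.
\end{lemma}

The following fact is well known.

\begin{lemma}\label{normal} If $A$ is a normal subgroup of a group $H$, then $[A,H^{(j)}]\leq\langle A\cap X_j(H)\rangle$ for all $j\geq0$.
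\end{lemma}
\begin{proof} Put $B_j=\langle A\cap X_j(H)\rangle$, a normal subgroup of $H$. The case $j=0$ is trivial. Modulo $B_{j+1}$, the elements of $A\cap X_j(H)$ commute with those of $X_j(H)$, so $[B_j,H^{(j)}]\leq B_{j+1}$. By the three subgroup lemma and induction,
\[[A,H^{(j+1)}]\leq[[A,H^{(j)}],H^{(j)}]\leq[B_j,H^{(j)}]\leq B_{j+1}.\qedhere\]
\end{proof}

We also need two results of Hall and Higman \cite[Theorems 2.1.1 and 2.1.2]{HH}; see also \cite[Section 3]{KS}. Only odd primes will be required.

\begin{lemma}\label{hh} Let $p$ be an odd prime, and let $H$ be a finite $p$-soluble linear group over a field of characteristic $p$ with no nontrivial normal $p$-subgroup. Let $g,h$ be elements of order $p^a>1$ in the same Sylow $p$-subgroup of $H$.
\begin{enumerate}
\item The minimal polynomial of $h$ has degree at least $(p-1)p^{a-1}$;
\item If $(g-1)^{p^a-1}=(h-1)^{p^a-1}=0$, then $g^{p^{a-1}}$ and $h^{p^{a-1}}$ commute.
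\end{enumerate}
\end{lemma}

Recall that a finite group is $p$-nilpotent if it has a normal $p$-complement. A normal subgroup of a finite soluble group $G$ that centralizes all chief $p$-factors of $G$ is $p$-nilpotent. The next lemma follows the arguments of Hall and Higman, Wilson \cite{Wil}, and Khukhro and Shumyatsky \cite[Section 3]{KS}. In those papers the exponent of a whole subgroup or coset is assumed to be bounded. What matters for us is that only short products are needed.

\begin{lemma}\label{short} Let $G$ be a finite soluble group, $D$ a normal subgroup, $p$ an odd prime, and $a\geq0$. Let $Y$ be a subset of a Sylow $p$-subgroup of $G$ with $1\in Y$. Suppose that
\begin{enumerate}
\item every chief $p$-factor $L/M$ of $G$ not centralized by $D$ is generated by the image of $L\cap Y$;
\item every product of $2a+1$ elements of $Y$ has order dividing $p^a$.
\end{enumerate}
Then $D$ has a series of length at most $2a+1$, consisting of normal subgroups of $G$, whose factors are $p$-nilpotent.
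\end{lemma}
\begin{proof} We use induction on $a$. If $a=0$, then $Y=\{1\}$. By (1), $D$ centralizes all chief $p$-factors, and so $D$ is $p$-nilpotent.

Let $a\geq1$ and put $q=p^{a-1}$. Denote by $S_i$ the set of products of $i$ elements of $Y$, and note that $S_i\subseteq S_{i+1}$. Let $A$ be the normal closure in $G$ of the commutators $[g^q,h^q]$ with $g,h\in S_{2a}$. Let $B$ be the product of $A$ and the normal closure of the elements $h^q$ with $h\in S_{2a-1}$.

Let $V=L/M$ be a chief $p$-factor of $G$ that is not centralized by $D$, written additively. The group $G/C_G(V)$ acts on $V$ faithfully and irreducibly, so Lemma \ref{hh} applies to it. For $h\in G$, $v\in V$ and any power $l$ of $p$, we have in $G/M$
\begin{equation}\label{power}
(hv)^l=h^lu,\quad\text{where}\quad u=v(1+h+\dots+h^{l-1})=v(h-1)^{l-1}.
\end{equation}

We first show that $A$ centralizes $V$. Let $h\in S_{2a}$ and $y\in L\cap Y$. Both $h$ and $hy$ lie in $S_{2a+1}$, so both have order dividing $p^a$. By \eqref{power}, the operator $(h-1)^{p^a-1}$ annihilates the image of $y$. By (1), it annihilates $V$. Thus, for each $h\in S_{2a}$, either $h^q$ acts trivially on $V$, or $h$ induces an automorphism of order $p^a$ satisfying $(h-1)^{p^a-1}=0$. Lemma \ref{hh}(2) now shows that $[g^q,h^q]$ acts trivially on $V$ for all $g,h\in S_{2a}$. Hence $A$ centralizes $V$.

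Next we show that $B$ centralizes $V$ whenever $A\leq M$. Let $h\in S_{2a-1}$ and $y\in L\cap Y$, and let $v$ be the image of $y$ in $V$. Both $h$ and $hy$ lie in $S_{2a}$, so $[(hy)^q,h^q]\in A\leq M$. By \eqref{power}, this says that
\[0=v(h-1)^{q-1}(h^q-1)=v(h-1)^{2q-1}.\]
Therefore $(h-1)^{2q-1}=0$ on $V$. Since $2q-1<(p-1)q$, Lemma \ref{hh}(1) shows that $h$ cannot induce an automorphism of order $p^a$. So $h^q$ acts trivially, and $B$ centralizes $V$.

It follows that $D\cap A$ centralizes all chief $p$-factors of $G$, and that $D\cap B$ centralizes all chief $p$-factors of $G/A$. Hence $D\cap A$ and $(D\cap B)/(D\cap A)$ are $p$-nilpotent. In $G/B$, the images of $D$ and $Y$ satisfy (1), and they satisfy (2) with $a-1$ in place of $a$. By induction $D/(D\cap B)$ has a series of the required kind of length at most $2a-1$. The lemma follows.
\end{proof}

\begin{proposition}\label{fitting} Assume Hypothesis \ref{hyp}, with $G$ finite and soluble. Then the Fitting height of $G$ is $(k,n)$-bounded.
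\end{proposition}
\begin{proof} Put $D=G^{(k)}$. Let $p$ be an odd prime, $P$ a Sylow $p$-subgroup of $G$, and $Y=P\cap X_k(G)$.

Let us check condition (1) of Lemma \ref{short}. Take a chief $p$-factor $V=L/M$ not centralized by $D$. Put $Q=P\cap L$ and $T=N_G(Q)$. Then $L=QM$, and $G=LT$ by the Frattini argument. Since $L$ centralizes $V$, we have $[V,T^{(k)}]=[V,D]=V$. So $[Q,T^{(k)}]$ maps onto $V$. By Lemma \ref{normal}, $[Q,T^{(k)}]$ lies in the subgroup generated by $Q\cap X_k(T)$, which is a subset of $L\cap Y$. This proves (1).

The set $Y$ is a normal symmetric subset of $P$ containing $X_k(P)$. By Lemma \ref{nilp}, any $\mu(k)$ elements of $Y$ generate a $p$-group of $(k,n)$-bounded order. So there is an integer $c\geq1$, depending only on $k$ and $n$, such that every product of $\mu(k)$ elements of $Y$ has order dividing $p^c$. Choose $r$, again depending only on $k$ and $n$, such that
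\[2^r\geq 2c\binom{r+k}{k}+1.\]
This is possible because the right-hand side is a polynomial in $r$. Put $a=c\binom{r+k}{k}$. Proposition \ref{halving}, applied to $P$, shows that every product of $2^r$ elements of $Y$ has order dividing $p^a$. As $2a+1\leq2^r$, condition (2) of Lemma \ref{short} holds. Thus $D$ has a normal series of length at most $2a+1$ with $p$-nilpotent factors. If $p$ does not divide $n$, then $Y=\{1\}$, and the same lemma shows that $D$ itself is $p$-nilpotent.

Refine these series successively, one for each odd prime dividing $n$. We obtain a normal series of $D$ of length at most $(2a+1)^n$ whose factors are $p$-nilpotent for every odd $p$. In such a factor, the intersection of the normal $p$-complements over all odd $p$ is a $2$-group with nilpotent quotient. Hence the Fitting height of $G$ is at most $k+2(2a+1)^n$.
\end{proof}

\section{On groups in which commutators have bounded order}

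We now pass from the Fitting height to local finiteness, following the general plan of Shumyatsky's earlier work \cite{Sh02,Sh12}. We use freely that a subgroup of index $i$ in a $t$-generator group has an $(i,t)$-bounded number of generators.

Call a finite group semisimple if it is a direct product of nonabelian simple groups. Two known results will be needed. Fumagalli, Leinen and Puglisi \cite{FLP} proved that a finite group satisfying a nontrivial law has a normal series, with soluble or semisimple factors, whose length is bounded in terms of the law. By a theorem of Jones \cite{Jones} and the classification, only finitely many nonabelian finite simple groups satisfy a given nontrivial law.

\begin{lemma}\label{index} Assume Hypothesis \ref{hyp}. Let $H$ be a $t$-generator subgroup of $G$ that is generated by some subset of $X_k(G)$. Then $H^{(i)}$ has finite $(i,n,t)$-bounded index in $H$ for every $i$.
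\end{lemma}
\begin{proof} The set $H\cap X_k(G)$ is normal in $H$ and generates $H$. So $H'$ is generated by the commutators of its elements, which again lie in $X_k(G)$. The group $H/H'$ has exponent dividing $n$, and hence order at most $n^t$. Therefore $H'$ satisfies the same hypothesis as $H$, with an $(n,t)$-bounded number of generators. The result follows by induction on $i$.
\end{proof}

\begin{proposition}\label{finite} Assume Hypothesis \ref{hyp}, with $G$ finite. Then any $t$ elements of $X_k(G)$ generate a subgroup $H$ of $(k,n,t)$-bounded order.
\end{proposition}
\begin{proof} In this proof ``bounded'' means $(k,n,t)$-bounded. By \cite{FLP} and Proposition \ref{fitting}, $G$ has a normal series of bounded length whose factors are nilpotent or semisimple. We use induction on the length of such a series, the case of length zero being trivial. Let $N$ be its first nontrivial term and put $A=H\cap N$. By induction applied to $G/N$, the index of $A$ in $H$ is bounded. So $A$ has a bounded number of generators.

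Suppose that $N$ is semisimple. Let $S$ be the direct product of the finitely many nonabelian finite simple groups satisfying $\delta_k^n=1$. Then $A$ lies in the variety generated by $S$. This variety is locally finite and depends only on $k$ and $n$, so $|A|$ is bounded.

Suppose that $N$ is nilpotent, and let $B=\langle A\cap X_k(G)\rangle$, a normal subgroup of $H$. By Lemma \ref{normal} we have $[A,H^{(k)}]\leq B$. Thus the centre of $H^{(k)}B/B$ has bounded index. By Schur's theorem, $H^{(k+1)}B/B$ has bounded order. Lemma \ref{index} shows that $H^{(k+1)}$ has bounded index in $H$, and so $B$ has bounded index too. Hence $B$ has a bounded number of generators. It is nilpotent and generated by $\delta_k$-values, so Lemma \ref{nilp} bounds its order.

In both cases $|H|$ is bounded.
\end{proof}

We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{mainth}] Clearly (3) implies (2), and (2) implies (1). We must define $f$ and deduce (3) from (1). Choose $k\geq1$ such that all $\delta_k$-values are $w$-values, and fix $m$. Let $F$ be the free group of countable rank in the variety defined by $w^n=1$. All sections of $F$ satisfy Hypothesis \ref{hyp}. Let $H$ be the subgroup of $F$ generated by the values of $w$ on $m$ disjoint tuples of free generators.

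Fern\'andez-Alcober and Morigi \cite[Theorem B]{FM} proved that in a soluble group the verbal subgroup of $w$ has a finite normal series whose factors are abelian and generated by $w$-values. So $w(F/F^{(k)})$ is periodic and soluble, and hence locally finite. Therefore $H\cap F^{(k)}$ has finite index in $H$. In particular it is finitely generated, and so it lies in a subgroup $K$ generated by finitely many elements of $X_k(F)$.

By Lemma \ref{index}, $K^{(k)}$ has finite index in $K$. Hence it is generated by finitely many elements of $X_k(K)$, say $t$ of them. In any finite quotient of $K$, Proposition \ref{finite} bounds the order of the image of $K^{(k)}$ in terms of $k$, $n$ and $t$. Thus there is a number $l$ such that all finite quotients of $K$ have order at most $l$. Put
\[f(m)=l\,|H:H\cap F^{(k)}|.\]
This number depends only on $w$, $n$ and $m$.

Now let $G$ satisfy $w^n=1$ and have $w(G)$ locally graded. A subgroup generated by $m$ values of $w$ is the image of $H$ under some homomorphism $\varphi\colon F\to G$. Choose a normal subgroup $R$ of $\varphi(K)$ whose index is finite and as large as possible. This index is at most $l$. The group $R$ is a finitely generated subgroup of $w(G)$ with no proper subgroup of finite index, so $R=1$. Hence $|\varphi(K)|\leq l$, and therefore $|\varphi(H)|\leq f(m)$.
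\end{proof}

\begin{proof}[Proof of Theorem \ref{a}] Subgroups of residually finite groups are locally graded, so Theorem \ref{mainth} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{b}] The class is evidently closed under taking subgroups and quotients. Let $G$ be a Cartesian product of groups in the class, and let $H$ be generated by $m$ values of $w$ in $G$. By Theorem \ref{mainth}, each coordinate projection of $H$ has order at most $f(m)$. A finitely generated group has only finitely many normal subgroups of index at most $f(m)$, so $H$ is finite. Thus $w(G)$ is locally finite. By Birkhoff's theorem the class is a variety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}] Choose $k\geq1$ such that all $\delta_k$-values are $w$-values, taking $k=1$ for $w=[x,y]$. Let $G$ be a finite group satisfying $w^n=1$, and let $Y$ consist of the $w$-values and their inverses. By Theorem \ref{mainth}, every product of $\mu(k)$ elements of $Y$ has order dividing $e=f(\mu(k))!$. The first assertion now follows from Proposition \ref{halving}.

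Let $w=[x,y]$, and let $G$ be finite and $d$-generated. Nikolov and Segal \cite{NS1} showed that every element of $G'$ is a product of $O(d^3)$ commutators, with an absolute implied constant. Hence the exponent of $G'$ divides $e^{r+1}$ for some $r\leq3\log_2d+O(1)$ that depends only on $d$. This number is at most $(2d)^C$ for a suitable $C=C(n)$. For a profinite group $G$, the same bound for the closed subgroup $G'$ follows by passing to the finite continuous quotients.
\end{proof}

\end{document}
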